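\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}

\title[Kolmogorov implies Bernoulli for stochastic flows]{Kolmogorov implies Bernoulli for nondegenerate stochastic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study compositions of independent random continuous maps with an arbitrary ergodic stationary measure. Suppose that the two-point motion has a continuous transition density near one pair of points in the support of its natural stationary measure. We prove that a $K$-system of finite entropy is then Bernoulli, both properties being relative to the noise. No hyperbolicity, differentiability, preservation of volume or rate of mixing is assumed. As a consequence, a nondegenerate stochastic flow with a positive top Lyapunov exponent is the product of its noise and a Bernoulli shift, even if it has zero exponents. The same holds for the stochastic Galerkin--Navier--Stokes equations and the Lorenz 96 model at small viscosity.
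\end{abstract}

\maketitle

\section{Introduction}

A fluid stirred by a random force is expected to be unpredictable even for an observer who knows the force exactly. For some finite-dimensional models this has been proved. Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} showed that the weakly damped Lorenz 96 model has a positive Lyapunov exponent, and Bedrossian and Punshon-Smith \cite{BPS} did so for Galerkin truncations of the 2D Navier--Stokes equations. Huang and Zhang \cite{HZ1} deduced that the latter have positive entropy and full-horseshoes. Positive entropy says that a part of the motion is as random as coin tossing. The Bernoulli property says that all of it is, and it determines the system up to isomorphism \cite{Orn}.

The usual route to the Bernoulli property is hyperbolicity. A weakly mixing SRB measure without zero Lyapunov exponents is Bernoulli \cite{Pes,Led}; see \cite{LuoY} for flows. If an exponent vanishes, even the $K$-property is not enough \cite{Kat,Kal,KRV}. Positive results in this case need further structure. The most general one, due to Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR} and extended to SRB measures in \cite{Mal}, assumes exponential mixing. The question of which skew products over a Bernoulli base are Bernoulli is raised in \cite{Dou}, and is answered there and in \cite{DQ} for particular classes.

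For random diffeomorphisms, Ledrappier and Young \cite{LY} proved that a stationary density gives the entropy formula and SRB sample measures, with no condition on the exponents. Their description of the finer ergodic properties \cite[Theorem C]{LY} does require that no exponent vanish. So does the theorem of Huang and Zhang \cite{HZ2}, which gives the $K$-property relative to the noise and applies to two-dimensional Lagrangian flows. This hypothesis is a real restriction. We know of no proof of it for the fluid models above, and it is false for every driftless incompressible stochastic flow in odd dimension (Remark~\ref{rem:odd}). In this paper we remove it. We show that a local condition on the noise closes the gap between the $K$-property and the Bernoulli property.

\subsection{Random dynamical systems and the two-point motion}

Let $X$ be a Polish space and $(\Xi,\nu)$ a standard probability space, with $\nu$ not a point mass. Let $f_\xi:X\to X$, $\xi\in\Xi$, be continuous maps depending measurably on $\xi$. Fix an ergodic stationary measure $\rho=\int (f_\xi)_*\rho\,\nu(d\xi)$. These data form a random dynamical system (RDS). It determines a stationary ergodic process $(\xi_j,x_j)_{j\in\Z}$, with law $\PP$, in which
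\[
x_{j+1}=f_{\xi_j}x_j,\qquad x_j\sim\rho,
\]
and $(\xi_i)_{i\ge j}$ is i.i.d.\ with law $\nu$ and independent of $(x_i)_{i\le j}$ and $(\xi_i)_{i<j}$. Let $F$ be the shift of this process. The \emph{noise} is $\omega=(\xi_j)\in\Omega=\Xi^\Z$, with shift $\theta$. We put
\[
\cN=\sigma(\omega),\qquad \cN_j=\sigma(\xi_i:i\ge j).
\]
The conditional law $\mu_\omega$ of $x_0$ given $\omega$ is the \emph{sample measure}. It depends only on $(\xi_j)_{j<0}$ and may be singular with respect to $\rho$. For homeomorphisms, $F$ is the skew product $(\omega,x)\mapsto(\theta\omega,f_{\xi_0}x)$ with the measure $\PP(d\omega)\mu_\omega(dx)$.

An \emph{observable} is a Borel map $c$ from $X$ to a finite set. We write $c_j=c(x_j)$, $c_I=(c_j)_{j\in I}$, $c_{<0}=(c_j)_{j<0}$, and so on. The entropy of $c$ and the entropy of the RDS are
\[
h(c)=H(c_0\mid c_{<0},\cN),\qquad h=\sup_c h(c).
\]

\begin{definition}
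The RDS is a \emph{$K$-system} if every finite partition that is not $\cN$-measurable has positive $F$-entropy relative to $\cN$. It is \emph{Bernoulli over the noise} if $F$ is isomorphic to the product of $\theta$ and a Bernoulli shift, by an isomorphism that is the identity on the coordinate $\omega$.
\end{definition}

The \emph{two-point motion} is the Markov chain on $X^2$ that sends $z=(x,y)$ to $f_\xi z=(f_\xi x,f_\xi y)$. Denote its kernel by $P$. The measure $\pi=\EE[\mu_\omega\otimes\mu_\omega]$ is stationary for $P$, and both its marginals are $\rho$. Our nondegeneracy condition is local.

\begin{itemize}
\item[(D)] There are a $\sigma$-finite Borel measure $\lambda$ on $X$, open sets $O,O'\subset X^2$ with $\pi(O)>0$ and $\lambda^{\otimes2}(O')>0$, and a continuous function $p:O\times O'\to(0,\infty)$, such that $P(z,dz')=p(z,z')\,\lambda^{\otimes2}(dz')$ on $O'$ for every $z\in O$.
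\end{itemize}

\subsection{Main results and discussion}

We write $\|\cdot\|$ for the total variation distance, normalized to be at most one.

\begin{thm}\label{thm:main}
Consider a $K$-system that satisfies \textup{(D)}.
\begin{enumerate}
\item[(a)] If $h<\infty$, the system is Bernoulli over the noise.
\item[(b)] For every observable $c$,
\[
\lim_{L\to\infty}\EE\,\big\|\PP(c_{\ge L}\in\cdot\mid\cN)-\PP(c_{\ge L}\in\cdot\mid\cN_0)\big\|=0 .
\]
\end{enumerate}
\end{thm}

Part (b) compares orbits started from $\mu_\omega$ with orbits started from $\rho$, under the same forcing. After a waiting time, their entire symbolic futures have almost the same law.

Next consider a Stratonovich equation with smooth coefficients on a closed connected manifold $M$ of dimension $d\ge2$:
\begin{equation}\label{eq:sde}
dx=V_0(x)\,dt+\sum_{k=1}^{K}V_k(x)\circ dW^k .
\end{equation}
For $t>0$, the time-$t$ maps of its flow form an RDS, in which $\xi_j$ is the Wiener increment on $[jt,(j+1)t]$. Let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents. The two-point motion is the diffusion on $M^2$ given by the fields $V_k^{(2)}(x,y)=(V_k(x),V_k(y))$. It satisfies \emph{H\"ormander's condition} at $z$ if the ideal generated by $V_1^{(2)},\dots,V_K^{(2)}$ in the Lie algebra generated by $V_0^{(2)},\dots,V_K^{(2)}$ spans $T_zM^2$.

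\begin{thm}\label{thm:sde}
Fix $t>0$.
\begin{enumerate}
\item[(a)] Let $\rho$ be a stationary measure of \eqref{eq:sde} that is ergodic for the time-$t$ maps. If H\"ormander's condition holds at one point of $\operatorname{supp}\pi$, then the time-$t$ system is Bernoulli over the noise if and only if it is a $K$-system.
\item[(b)] Suppose that the Lie algebra generated by $V_1^{(2)},\dots,V_K^{(2)}$ spans at every pair of distinct points. Then the stationary measure is unique. If $\lambda_1>0$, the time-$t$ system is Bernoulli over the noise, with entropy $t\sum_i\lambda_i^+$.
\end{enumerate}
\end{thm}

Finally we consider two fluid models. The Lorenz 96 model on $\R^d$ is
\begin{equation}\label{eq:l96}
dx_i=\big((x_{i+1}-x_{i-2})x_{i-1}-\epsilon x_i\big)\,dt+q_i\,dW^i,\qquad i\in\Z/d\Z .
\end{equation}
The Galerkin--Navier--Stokes system is the 2D vorticity equation on $(\R/2\pi\Z)^2$ with viscosity $\epsilon$, projected on the Fourier modes $0<|k|_\infty\le N$. It is forced by independent white noises on $\cos(k\cdot x)$ and $\sin(k\cdot x)$ for $k$ in a set $\mathcal K$ of modes. Start from $\pm\mathcal K$ and repeatedly adjoin the retained modes $j+k$, where $j$ is already present, $k\in\pm\mathcal K$, and $j,k$ are neither parallel nor of equal length. As in \cite{BPS}, $\mathcal K$ is \emph{hypoelliptic} if all retained modes are reached. An example is $\{(1,0),(1,1)\}$.

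\begin{thm}\label{thm:fluid}
Consider \eqref{eq:l96} with $d\ge7$ and $q_1q_2\ne0$, or the Galerkin--Navier--Stokes system with $N\ge392$ and hypoelliptic $\mathcal K$, with its unique stationary measure. Whenever $\lambda_1>0$, and in particular for all sufficiently small $\epsilon>0$, every time-$t$ system is Bernoulli over the noise, with entropy $t\sum_i\lambda_i^+$.
\end{thm}

\begin{rem}
Take two systems as in Theorem~\ref{thm:sde}(b) or Theorem~\ref{thm:fluid} with $\lambda_1>0$, driven by the same Wiener process. By Ornstein's theorem \cite{Orn}, their time-$t$ maps are conjugate by random isomorphisms of the sample measures if and only if the sums $\sum_i\lambda_i^+$ agree. We do not construct a single conjugacy for all $t$, and we do not treat the untruncated Navier--Stokes equations.
\end{rem}

\begin{rem}\label{rem:odd}
If $V_0=0$ and the $V_k$ are divergence free, then the time-$t$ map preserves volume and has the same law as its inverse. Hence $\lambda_i=-\lambda_{d+1-i}$, and the middle exponent vanishes when $d$ is odd. Theorem~\ref{thm:sde} applies to such flows.
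\end{rem}

The proof of Theorem~\ref{thm:main} uses no invariant manifolds. We compare two conditional laws of a long future itinerary by a second moment, which counts pairs of orbits with the same itinerary. This is the computation behind the leftover hash lemma \cite{ILL}. We sort the pairs by the last time at which the two-point motion regenerates, in the sense of \cite{AN,Num}. The $K$-property then enters twice. It identifies the contribution of recent regenerations, and it makes the contribution of remote ones exponentially small once atypical orbits are discarded. We discard these orbits at all scales simultaneously, following the pattern of Berestycki's construction of Gaussian multiplicative chaos \cite{Ber}.

Section~\ref{sec:prelim} contains the entropy theory and a criterion for the Bernoulli property. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. In Section~\ref{sec:appl} we verify its hypotheses for differential equations and prove Theorems~\ref{thm:sde} and~\ref{thm:fluid}.

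\section{Entropy, the Pinsker $\sigma$-algebra and Bernoulli systems}\label{sec:prelim}

All relations between $\sigma$-algebras are modulo null sets. For a finite-valued random variable $Y$, the symbol $\PP(Y\mid\mathcal G)$ denotes the conditional probability of the value that $Y$ actually takes.

\subsection{The Pinsker $\sigma$-algebra}

The relative Pinsker $\sigma$-algebra $\Pi\supset\cN$ is generated by the finite partitions of zero entropy relative to $\cN$. Thus the RDS is a $K$-system exactly when $\Pi=\cN$. We use the following standard parts of the relative Rokhlin--Sinai theory; see \cite{GTW,Zh}.

\begin{itemize}
\item[(P1)] For an observable $c$, the two tails
\[
\bigcap_n\big(\sigma(c_{\le-n})\vee\cN\big)\qquad\text{and}\qquad\bigcap_n\big(\sigma(c_{\ge n})\vee\cN\big)
\]
coincide. Call this $\sigma$-algebra $T(c)$. Then $\Pi$ is the join of the $T(c)$ over all observables.
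\item[(P2)] All powers of $F$ have the same $\Pi$. The entropy of a partition relative to $\Pi$ equals its entropy relative to $\cN$.
\end{itemize}
In particular, every power of a $K$-system is ergodic.

\subsection{Information about the past noise}

Fix an observable $c$. Define, with $I$ denoting mutual information,
\[
H_n=H(c_{[0,n)}\mid\cN_0),\qquad a_r=I\big(\xi_{-1}\,;\,c_{\ge r},\xi_{\ge0}\big)\quad(r\ge0).
\]
The sequence $a_r$ is nonincreasing. The chain rule, stationarity and the independence of the $\xi_j$ give
\begin{equation}\label{eq:chain}
I\big(\xi_{[-l,0)}\,;\,c_{\ge r},\xi_{\ge0}\big)=a_r+\dots+a_{r+l-1}.
\end{equation}

\begin{lemma}\label{lem:info}
We have $H_n=nh(c)+o(n)$. The numbers $a_r$ are finite and tend to zero.
\end{lemma}

\begin{proof}
By stationarity, $H_{n+1}-H_n=H(c_0\mid c_{[-n,0)},\cN_{-n})$, and this decreases to $h(c)$. This proves the first assertion, and also $H_{n+l}-H_n\ge l\,h(c)$. Since $H_{n+l}\le H_l+H(c_{[0,n)}\mid\cN_{-l})$, we obtain
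\[
I\big(\xi_{[-l,0)}\,;\,c_{[0,n)},\xi_{\ge0}\big)=H_n-H(c_{[0,n)}\mid\cN_{-l})\le H_l-l\,h(c).
\]
Let $n\to\infty$. By \eqref{eq:chain}, $a_0+\dots+a_{l-1}\le H_l-l\,h(c)=o(l)$.
\end{proof}

The $K$-property is defined by conditioning on all of the noise. The next lemma shows that it suffices to condition on the future noise.

\begin{lemma}\label{lem:tail}
In a $K$-system, $\bigcap_r(\sigma(c_{\ge r})\vee\cN_0)=\cN_0$. Consequently, for every bounded Borel function $\varphi$ on $X$ and every $l\ge0$,
\[
\EE\big[\varphi(x_{-l})\mid c_{\ge r},\cN_{-l}\big]\longrightarrow\rho(\varphi)\quad\text{in }L^2\text{ as }r\to\infty .
\]
\end{lemma}

\begin{proof}
Call the intersection $\mathcal T$. By \eqref{eq:chain} and Lemma~\ref{lem:info}, $\mathcal T$ is independent of $\xi_{[-l,0)}$ for every $l$, and hence of $\xi_{<0}$. As $\cN_0\subset\mathcal T$, it follows that $\PP(S\mid\cN)=\PP(S\mid\cN_0)$ for $S\in\mathcal T$. But $\mathcal T\subset T(c)=\cN$, so the left side is $\one_S$. Thus $S\in\cN_0$. The last assertion follows from stationarity and reverse martingale convergence.
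\end{proof}

\subsection{A criterion for the Bernoulli property}

We use three results of Thouvenot \cite{Th}; see also \cite{Kie}. They concern ergodic systems of finite entropy over a fixed factor.
\begin{itemize}
\item An intermediate factor of a relatively Bernoulli extension is relatively Bernoulli.
\item A finite-valued process is relatively Bernoulli if, for every $\delta>0$, it can be joined over the factor to a relatively Bernoulli process from which it differs at time zero with probability less than $\delta$.
\item An increasing union of relatively Bernoulli extensions is relatively Bernoulli.
\end{itemize}
The noise may have infinite entropy, so we reduce to this setting by an orbit equivalence, as in \cite{RW,DP}. Condition \eqref{eq:qwb} below is a relative, one-sided form of the quite weak Bernoulli property of \cite{BS}.

\begin{proposition}\label{prop:crit}
Let $h<\infty$. Suppose that there is a refining sequence of observables which generates the Borel $\sigma$-algebra of $X$, and that each member $c$ satisfies the following. For every $\varepsilon>0$, with $L=\lceil\varepsilon n\rceil$,
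\begin{equation}\label{eq:qwb}
\lim_{n\to\infty}\EE\,\big\|\PP(c_{[L,L+n)}\in\cdot\mid c_{<-L},\cN)-\PP(c_{[L,L+n)}\in\cdot\mid\cN)\big\|=0 .
\end{equation}
Then the RDS is Bernoulli over the noise.
\end{proposition}

\begin{proof}
Fix such a $c$ and $\varepsilon>0$. Put $n'=n+2L$ and
\[
e(\omega)=\EE\Big[\big\|\PP(c_{[2L,n')}\in\cdot\mid c_{<0},\cN)-\PP(c_{[2L,n')}\in\cdot\mid\cN)\big\|\;\Big|\;\cN\Big].
\]
For large $n$, \eqref{eq:qwb} and the strong Rokhlin lemma give a tower for $\theta$ of height $n'$ and measure at least $1-\varepsilon$, whose base $\Omega_0$ satisfies $\EE[e\mid\Omega_0]\le\varepsilon$.

Adjoin an independent i.i.d.\ sequence of uniform variables. Whenever $\theta^j\omega\in\Omega_0$, use the $j$th of them to replace the word $c_{[j+2L,j+n')}$ by a new word. Do this by a maximal coupling, conditionally on $\cN$ and $c_{<j}$, so that the new word has conditional law $\PP(c_{[j+2L,j+n')}\in\cdot\mid\cN)$. Put a fixed symbol at all remaining times. The resulting stationary process $\tilde c$ satisfies $\PP(\tilde c_0\ne c_0)\le2\varepsilon+2L/n'\le5\varepsilon$.

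Given $\cN$, the new words are independent. Indeed, the earlier ones are functions of $\omega$, $c_{<j}$ and the earlier uniform variables. Therefore $(\omega,\tilde c)$ is a factor, over $\Omega$, of the product of $\theta$ and an i.i.d.\ shift. After discretizing this shift, which changes $\tilde c_0$ with arbitrarily small probability, we may assume that it is finite-valued.

By Dye's theorem \cite{Dye}, there is a map $\theta'\omega=\theta^{k(\omega)}\omega$ that has the same orbits as $\theta$ and is isomorphic to the dyadic odometer. Make the same time change in every extension of $\theta$. For fixed $\omega$ it only renumbers the points of an orbit. Hence it preserves joinings over $\Omega$ and invariant $\sigma$-algebras containing $\cN$. It carries the product of $\theta$ and an i.i.d.\ shift to the product of $\theta'$ and that shift, and conversely. It also preserves relative entropy \cite{RW}.

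After the time change all the systems concerned have finite entropy. Thouvenot's results show in turn that $\tilde c$, then $c$, and then the whole system are relatively Bernoulli over $\theta'$. Reversing the time change completes the proof.
\end{proof}

\section{A nondegenerate $K$-system is Bernoulli}\label{sec:main}

Throughout this section the RDS is a $K$-system that satisfies (D).

\subsection{Regeneration of the two-point motion}

\begin{lemma}\label{lem:split}
There are a measurable function $q_\xi(z)\in[0,1]$ that is continuous in $z\in X^2$, a function $s:X^2\to[0,1]$, and a probability measure $\vartheta=(g_1\rho)\otimes(g_2\rho)$ with $g_1,g_2$ bounded, such that
\begin{equation}\label{eq:split}
\int q_\xi(z)\,\delta_{f_\xi z}\,\nu(d\xi)=s(z)\,\vartheta\qquad\text{for all }z\in X^2 .
\end{equation}
Moreover, there are $\beta\in(0,1)$, a measurable set $G\subset\Xi$ and open sets $U_1,U_2\subset X$ with $\nu(G)\,\pi(U_1\times U_2)>0$, such that $q_\xi\ge\beta$ on $U_1\times U_2$ for all $\xi\in G$.
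\end{lemma}

\begin{proof}
Take $z_0\in O\cap\operatorname{supp}\pi$ and $z_0'\in O'\cap\operatorname{supp}\lambda^{\otimes2}$, and put $p_0=p(z_0,z_0')/2$. Choose continuous $[0,1]$-valued functions $\chi$ on $X^2$ and $\phi_1,\phi_2$ on $X$ such that $\chi(z)\phi_1(x')\phi_2(y')$ is positive at $(z_0,z_0')$ and has support in $\{p>p_0\}\subset O\times O'$. For $z'=(x',y')$ put
\[
q(z,z')=\frac{p_0\,\chi(z)\phi_1(x')\phi_2(y')}{p(z,z')},
\]
extended by zero, and let $q_\xi(z)=q(z,f_\xi z)$. The left side of \eqref{eq:split} equals $p_0\chi(z)\,(\phi_1\lambda)\otimes(\phi_2\lambda)$. This gives \eqref{eq:split} with a product probability measure $\vartheta$ and a continuous $s$ such that $s(z_0)>0$.

Stationarity gives $\pi=\pi P\ge\pi(s)\vartheta$, and $\pi(s)>0$. So both marginals of $\vartheta$ are at most $\rho/\pi(s)$. Finally, $q_\xi(z_0)>0$ on a set of $\xi$ of positive measure. By continuity, and since $z_0$ has a countable neighborhood base, we can find $\beta$, $G$ and a neighborhood $U_1\times U_2$ of $z_0$ as required.
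\end{proof}

Fix an observable $c$ for which $U_1$ and $U_2$ are unions of level sets. Every observable has a refinement of this kind. For integers $L,n\ge1$ and $l\ge0$, put
\[
Z=c_{[L,L+n)},\qquad w_l(b)=\PP(Z=b\mid\cN_{-l}),\qquad w=w_0,\qquad M_l=\frac{w_l(Z)}{w(Z)} .
\]

Given the noise, a point $x$ placed at time $-l$ determines an orbit $(x_j)_{j\ge-l}$. We regard events and variables that depend on this orbit as functions of $x$. Under $\PP$, the point $x$ has law $\rho$ and is independent of $\cN_{-l}$. For a pair $z=(x,y)$ placed at time $-l$, with orbit $z_j=(x_j,y_j)$, define
\begin{gather*}
\Psi(z)=\frac{\one\{Z(x)=Z(y)\}}{w(Z(x))},\qquad Q_l(z)=\prod_{j=-l}^{-1}\big(1-q_{\xi_j}(z_j)\big),\\
N_l(z)=\#\{j\in[-l,0):\xi_j\in G,\ x_j\in U_1,\ y_j\in U_2\}.
\end{gather*}
One may think of $Q_l$ as the probability that the pair does not regenerate during $[-l,0)$. By Lemma~\ref{lem:split}, $Q_l\le(1-\beta)^{N_l}$.

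\subsection{Remote regenerations}

\begin{lemma}\label{lem:far}
There are $\gamma>0$ and integers $k,L_0$ with the following property. For $L\ge L_0$, $n\ge1$ and $l>k$ there are events $\Gamma_l$, determined by $c_{[-l,0)}$, $Z$ and $\xi_{\ge-l}$, such that
\begin{gather}
\lim_{l_0\to\infty}\ \sup_{L\ge L_0,\,n\ge1}\ \PP\Big(\bigcup_{l\ge l_0}\Gamma_l^c\Big)=0,\label{eq:typ}\\
\EE\iint\one_{\Gamma_l}(x)\one_{\Gamma_l}(y)\,\Psi\,(1-\beta)^{N_l}\,\rho(dx)\rho(dy)\le e^{-4\gamma l}.\label{eq:far}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Choice of constants.} Put $\tau=\frac12\nu(G)\pi(U_1\times U_2)$ and $v_j=\one_{U_2}(x_j)$. For integers $k,r\ge1$ let
\[
p_j(v)=\PP(v_j=v\mid\xi_{[j-k,j)})\quad(v=0,1),\qquad
\Phi_j=\log\frac{\PP(v_j\mid c_{\ge j+r},\cN)}{p_j(v_j)} .
\]
The sequence $\Phi_j$ is stationary and integrable, and
\[
\EE\Phi_0=H(v_0\mid\xi_{[-k,0)})-H(v_0\mid c_{\ge r},\cN).
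\]
As $k,r\to\infty$ both entropies tend to $H(v_0\mid\cN)$, the second by the $K$-property. Also $p_0(1)\to\mu_\omega(U_2)$ in $L^1$, so that
\[
\EE\big[\one_G(\xi_0)\one_{U_1}(x_0)p_0(1)\big]\longrightarrow\nu(G)\,\EE\big[\mu_\omega(U_1)\mu_\omega(U_2)\big]=2\tau .
\]
Fix $k$ and $r$ such that this expectation exceeds $\tau$ and $\EE\Phi_0<\beta\tau/4$. Put $\gamma=\beta\tau/(8r)$. By Lemma~\ref{lem:info} there is $r'$ with $a_{r'}<\gamma/2$. Let $L_0=\max(r,r')$.

Split $J_l=[-l+k,0)$ into its $r$ residue classes modulo $r$. Let $\Gamma_l$ be the event that the following three conditions hold:
\begin{enumerate}
\item[(i)] $\sum_{j\in J_l}\one_G(\xi_j)\one_{U_1}(x_j)p_j(1)\ge\tau l$;
\item[(ii)] $\PP(v_J\mid Z,\cN_{-l})\le e^{3\gamma l}\prod_{j\in J}p_j(v_j)$ for each residue class $J$;
\item[(iii)] $M_l\le e^{\gamma l}$.
\end{enumerate}
For $j\in J_l$ the function $p_j$ is $\cN_{-l}$-measurable. So $\Gamma_l$ depends only on the stated variables.

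\emph{Proof of \eqref{eq:typ}.} By the ergodic theorem, (i) holds almost surely for all large $l$. It does not involve $L$ or $n$.

For (ii), consider
\[
R=\prod_{j\in J}\frac{\PP(v_j\mid v_{J\cap(j,0)},Z,\cN_{-l})}{\PP(v_j\mid c_{\ge j+r},\cN)} .
\]
Condition on $\sigma(c_{\ge j+r})\vee\cN$. Since $L\ge r$, this fixes $Z$, $v_{J\cap(j,0)}$ and all factors with index greater than $j$. The $j$th factor has conditional expectation at most one. Integrating out the factors in increasing order of $j$ gives $\EE R\le1$, and so $\PP(R>e^{\gamma l})\le e^{-\gamma l}$. Now
\[
\PP(v_J\mid Z,\cN_{-l})=R\,\exp\Big(\sum_{j\in J}\Phi_j\Big)\prod_{j\in J}p_j(v_j).
\]
The map $F^r$ is ergodic and $\EE\Phi_0/r<2\gamma$. Hence, almost surely, $\sum_{j\in J}\Phi_j\le2\gamma l$ for all large $l$ and all classes $J$. These sums do not involve $L$ or $n$.

For (iii), write $M_l=\prod_{j=-l}^{-1}m_j$, where $m_j=\PP(Z\mid\cN_j)/\PP(Z\mid\cN_{j+1})$. Let $\mathcal G_j=\sigma(c_{\ge j+1+r'})\vee\cN_{j+1}$. Since $a_{r'}<\infty$, the conditional law of $\xi_j$ given $\mathcal G_j$ has a density with respect to $\nu$. Let $D_j$ be its value at $\xi_j$. The sequence $\log D_j$ is stationary and integrable, with mean $a_{r'}$.

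As $L\ge r'$, the $\sigma$-algebra $\mathcal G_j$ fixes $Z$ and all $m_i,D_i$ with $j<i<0$. For fixed $Z$ and $\xi_{>j}$, the integral of $m_j$ against $\nu(d\xi_j)$ is one. Therefore $\EE[m_j/D_j\mid\mathcal G_j]\le1$, and as before
\[
\PP\Big(M_l>e^{\gamma l/2}\prod_{j=-l}^{-1}D_j\Big)\le e^{-\gamma l/2}.
\]
Almost surely, $\prod_{j=-l}^{-1}D_j\le e^{\gamma l/2}$ for all large $l$, and this product does not involve $L$ or $n$. The exponential bounds are summable in $l$, so \eqref{eq:typ} follows.

\emph{Proof of \eqref{eq:far}.} Fix the noise and $x\in\Gamma_l$, and put $b=Z(x)$. Let $S=\{j\in J_l:\xi_j\in G,\ x_j\in U_1\}$. By (i), some residue class $J$ satisfies $\sum_{j\in J\cap S}p_j(1)\ge\tau l/r$. We have $N_l(x,y)\ge\sum_{j\in J\cap S}v_j(y)$. Summing over the possible words $v_J(y)$ and using (ii) for $y$, we get
\begin{align*}
\int\one_{\Gamma_l}(y)\one\{Z(y)=b\}(1-\beta)^{N_l}\,\rho(dy)
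&\le w_l(b)\,e^{3\gamma l}\prod_{j\in J\cap S}\big(1-\beta p_j(1)\big)\\
&\le w_l(b)\,e^{3\gamma l-\beta\tau l/r}=w_l(b)\,e^{-5\gamma l}.
\end{align*}
Divide by $w(b)$, use (iii), and integrate over $x$ and the noise.
\end{proof}

\subsection{Recent regenerations}

Put $t_l=\EE\int Q_l\,d\vartheta$, where the pair is placed at time $-l$. This number does not depend on $L$ or $n$.

\begin{lemma}\label{lem:near}
Fix $l\ge0$ and $\eta>0$. As $L\to\infty$, uniformly in $n$, we have $\PP(M_l>1+\eta)\to0$ and
\[
\EE\int\one\{M_l(x)\le1+\eta\}\,\Psi\,Q_l\,d\vartheta\le(1+\eta)\,t_l+o(1).
\]
\end{lemma}

\begin{proof}
The function $M_l$ is the density of the joint law of $\xi_{[-l,0)}$ and $(Z,\xi_{\ge0})$ with respect to the product of their laws. By \eqref{eq:chain}, their mutual information is at most $l\,a_L$. Pinsker's inequality gives $\EE(1-1/M_l)^+\le\sqrt{l\,a_L/2}$, which proves the first assertion.

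Let $\Lambda$ be the law of $(\xi_{\ge-l},x,y)$, where $x$ and $y$ are conditionally independent copies of $x_{-l}$ given $Z$ and $\cN_{-l}$. Let $\Lambda_0$ be its law when the noise, $x\sim\rho$ and $y\sim\rho$ are independent. Then $d\Lambda/d\Lambda_0=\Psi/M_l$. So the integral in the statement is at most $(1+\eta)\int g_1(x)g_2(y)Q_l\,d\Lambda$. It remains to show that
\begin{equation}\label{eq:join}
\int g_1(x)g_2(y)Q_l\,d\Lambda\longrightarrow\int g_1(x)g_2(y)Q_l\,d\Lambda_0=t_l .
\end{equation}

For bounded Borel functions $\chi$ of $\xi_{[-l,0)}$ and $\varphi,\psi$ on $X$,
\[
\int\chi\,\varphi(x)\psi(y)\,d\Lambda=\EE\Big[\chi\;\EE[\varphi(x_{-l})\mid Z,\cN_{-l}]\;\EE[\psi(x_{-l})\mid Z,\cN_{-l}]\Big].
\]
Since $Z$ is a function of $c_{\ge L}$, Lemma~\ref{lem:tail} shows that this tends to $\EE[\chi]\rho(\varphi)\rho(\psi)$, uniformly in $n$.

Now let $X_0\subset X$ be compact. Both $\Lambda$ and $\Lambda_0$ give mass at most $2\rho(X\setminus X_0)$ to $\{(x,y)\notin X_0^2\}$. The restriction of $Q_l$ to $X_0^2$ is a bounded measurable function of $\xi_{[-l,0)}$ with values in the separable space $C(X_0^2)$. By the Stone--Weierstrass theorem, it can be approximated in $L^1(\nu^{\otimes l};C(X_0^2))$ by finite sums of products $\chi\,\varphi(x)\psi(y)$. The noise has the same law under $\Lambda$ and $\Lambda_0$, so this approximation is uniform in $L$ and $n$. As $g_1,g_2$ are bounded and $\rho$ is tight, \eqref{eq:join} follows.
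\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $m\ge L$. We treat two choices of a $\sigma$-algebra $\mathcal P$ at once:
\begin{enumerate}
\item[(I)] $\mathcal P=\cN_{-m}$, with $m\ge L$ and $n$ arbitrary;
\item[(II)] $\mathcal P=\sigma(c_{<-m})\vee\cN$, with $m=L=\lceil\varepsilon n\rceil$ for a fixed $\varepsilon>0$.
\end{enumerate}

\begin{proposition}\label{prop:key}
In both cases, $\EE\|\PP(Z\in\cdot\mid\mathcal P)-w\|\to0$ as $L\to\infty$, uniformly in the remaining parameters.
\end{proposition}

\begin{proof}
Let $\sigma_*$ be the conditional law of $x_{-m}$ given $\mathcal P$. In case (I) it is $\rho$. In case (II) it is a function of $c_{<-m}$ and $\xi_{<-m}$. In both cases it is independent of $\cN_{-m}$.

\emph{Step 1: the truncation.} Let $C=c_{[-m,L+n)}$, and let $\Gamma_*$ be the event
\[
\PP(C\mid\mathcal P)\le e^{\gamma m}\,\PP(C\mid\cN_{-m}).
\]
It always holds in case (I). In case (II), the logarithm of the ratio of these two probabilities has mean $H_{2m+n}-(2m+n)h(c)$, which is $o(m)$ by Lemma~\ref{lem:info}. Its negative part has mean at most one, because the reciprocal of the ratio has mean at most one. So $\PP(\Gamma_*)\to1$ by Markov's inequality.

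Fix $\eta>0$. Choose $l_0>k$ such that the supremum in \eqref{eq:typ} is at most $\eta$ and
\[
\|g_1\|_\infty\|g_2\|_\infty\sum_{l\ge l_0}e^{-4\gamma l}\le\eta .
\]
For $L\ge\max(L_0,l_0)$ put
\[
\Gamma=\Gamma_*\cap\bigcap_{l_0\le l\le m}\Gamma_l\cap\bigcap_{0\le l<l_0}\{M_l\le1+\eta\},\qquad
\widetilde w(b)=\PP(\Gamma\cap\{Z=b\}\mid\mathcal P).
\]
By Lemmas~\ref{lem:far} and~\ref{lem:near}, $\PP(\Gamma)\ge1-\eta-o(1)$. The event $\Gamma$ is determined by $\mathcal P$ and $C$. Hence, with the pair placed at time $-m$,
\begin{equation}\label{eq:second}
\mathfrak M:=\EE\sum_b\frac{\widetilde w(b)^2}{w(b)}=\EE\iint\one_\Gamma(x)\one_\Gamma(y)\,\Psi\,\sigma_*(dx)\sigma_*(dy).
\end{equation}
Terms with $w(b)=0$ are omitted; almost surely $\widetilde w(b)=0$ for such $b$.

\emph{Step 2: the last regeneration.} Along the orbit of the pair we have the telescoping identity
\begin{equation}\label{eq:last}
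1=Q_m(z_{-m})+\sum_{l=0}^{m-1}q_{\xi_{-l-1}}(z_{-l-1})\,Q_l(z_{-l}).
\end{equation}
Let $u_l=\EE\int s(z_{-l-1})\,d\sigma_*^{\otimes2}\in[0,1]$. When the pair is sampled from $\sigma_*^{\otimes2}$, the variables $z_{-l-1}$, $\xi_{-l-1}$ and $\xi_{\ge-l}$ are independent. So \eqref{eq:split} gives, for every measurable $\Theta\ge0$,
\begin{equation}\label{eq:regen}
\EE\int q_{\xi_{-l-1}}(z_{-l-1})\,\Theta(z_{-l},\xi_{\ge-l})\,d\sigma_*^{\otimes2}=u_l\,\EE\int\Theta(z,\xi_{\ge-l})\,\vartheta(dz).
\end{equation}
Taking $\Theta=Q_l$ and using \eqref{eq:last}, we find
\begin{equation}\label{eq:one}
\sum_{l=0}^{m-1}u_lt_l\le1 .
\end{equation}

\emph{Step 3: the second moment.} Insert \eqref{eq:last} into \eqref{eq:second}. There are three kinds of terms.

For $l<l_0$, replace $\one_\Gamma(x)\one_\Gamma(y)$ by $\one\{M_l(x)\le1+\eta\}$. Then \eqref{eq:regen} applies. By Lemma~\ref{lem:near} and \eqref{eq:one}, these terms sum to at most $1+\eta+o(1)$.

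For $l_0\le l<m$, replace $\Gamma$ by $\Gamma_l$ and $Q_l$ by $(1-\beta)^{N_l}$. Again \eqref{eq:regen} applies. By \eqref{eq:far} and the choice of $l_0$, these terms sum to at most $\eta$.

In the term with $Q_m$, replace $\Gamma$ by $\Gamma_*\cap\Gamma_m$ and $Q_m$ by $(1-\beta)^{N_m}$. The integrand now depends on $x$ and $y$ only through the words $C(x)$ and $C(y)$. On $\Gamma_*$, the $\sigma_*$-measure of such a word is at most $e^{\gamma m}$ times its $\rho$-measure. By \eqref{eq:far}, this term is at most $e^{2\gamma m}e^{-4\gamma m}=o(1)$.

Altogether, $\mathfrak M\le1+2\eta+o(1)$.

\emph{Step 4: conclusion.} We have
\[
\EE\sum_b\frac{(\widetilde w(b)-w(b))^2}{w(b)}=\mathfrak M-2\,\PP(\Gamma)+1\le4\eta+o(1).
\]
By the Cauchy--Schwarz inequality, $\EE\sum_b|\widetilde w(b)-w(b)|\le2\sqrt\eta+o(1)$. Also
\[
\EE\sum_b\big|\PP(Z=b\mid\mathcal P)-\widetilde w(b)\big|=\PP(\Gamma^c)\le\eta+o(1).
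\]
Since $\eta$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In case (II) we have $\cN_0\subset\cN\subset\mathcal P$. By Jensen's inequality, Proposition~\ref{prop:key} also gives $\EE\|\PP(Z\in\cdot\mid\cN)-w\|\to0$. So \eqref{eq:qwb} holds for every observable for which $U_1$ and $U_2$ are unions of level sets. Part (a) follows from Proposition~\ref{prop:crit}.

For (b) we may refine $c$. In case (I), let $m\to\infty$ and use martingale convergence. Then let $n\to\infty$; the distances for the words of length $n$ increase to the distance for the infinite future.
\end{proof}

\section{Proofs of Theorems~\ref{thm:sde} and~\ref{thm:fluid}}\label{sec:appl}

\subsection{The $K$-property}

Let $\Delta$ be the diagonal of $X^2$. As in \cite{HZ1,HZ2}, we consider the relatively independent joining over a part of the Pinsker $\sigma$-algebra. Here it is identified by the two-point motion.

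\begin{proposition}\label{prop:K}
Suppose that the maps $f_\xi$ are injective, that $h>0$, and that $P$ has at most one stationary probability measure on $X^2\setminus\Delta$. Then $\pi(\Delta)=0$ and the RDS is a $K$-system.
\end{proposition}

\begin{proof}
Fix an observable $c$ and write $T=T(c)$. Let $\zeta$ be the conditional law of $x_0$ given $T$, and put $\pi_c=\EE[\zeta\otimes\zeta]$. For constant $c$ this is $\pi$.

The future noise $\xi_{\ge0}$ is independent of $x_{\le0}$ and $\xi_{<0}$. So $\zeta$ is the limit of the conditional laws of $x_0$ given $c_{\le-n}$ and $\xi_{<0}$, and it is independent of $\xi_0$. Since $T$ is $F$-invariant and contains $\cN$, we have $\zeta\circ F=(f_{\xi_0})_*\zeta$. Therefore $\pi_c$ is stationary for $P$.

By injectivity, the function $\kappa=\zeta(\{x_0\})$ is $F$-invariant, and hence constant. If $\kappa>0$, then $\zeta$ is almost surely uniform on $1/\kappa$ points. In that case $H(c'_{[0,n)}\mid T)\le\log(1/\kappa)$ for every observable $c'$ and every $n$. As $T\subset\Pi$, (P2) gives $h=0$, a contradiction. So $\pi_c(\Delta)=\kappa=0$.

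By uniqueness, $\pi_c=\pi$. Testing this on $\varphi\otimes\varphi$ shows that $\EE[\varphi(x_0)\mid T]$ and $\EE[\varphi(x_0)\mid\cN]$ have the same $L^2$ norm. Since $\cN\subset T$, they are equal. Thus $x_0$ is conditionally independent of $T$ given $\cN$. By invariance, so is each $x_{-j}$. The $\sigma$-algebras $\sigma(x_{-j})\vee\cN$ increase to the full $\sigma$-algebra, so $T=\cN$. Now apply (P1).
\end{proof}

\subsection{Hypoelliptic two-point motion}

In this subsection $M$ may be noncompact, provided that \eqref{eq:sde} generates a flow of diffeomorphisms. Let $P_t$ be the two-point kernel at time $t$.

Suppose that H\"ormander's condition holds on an open set $O\subset M^2$. We recall from \cite{IK} that for $z\in O$ the restriction of $P_t(z,\cdot)$ to $O$ has a density $p_t(z,z')$ which is smooth on $(0,\infty)\times O\times O$. Indeed, if $\mathcal L$ is the generator, the kernel is annihilated by $2\partial_t-\mathcal L_z-\mathcal L^*_{z'}$, and this operator is hypoelliptic there by \cite{Hor}. Consequently,
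\begin{equation}\label{eq:D}
\text{(D) holds at time $t$ if $P_t(z_0,O)>0$ for some $z_0\in O\cap\operatorname{supp}\pi$.}
\end{equation}

\begin{lemma}\label{lem:global}
Suppose that H\"ormander's condition holds on $M^2\setminus\Delta$, and that $P_t(z,O)>0$ for every $z\notin\Delta$ and every nonempty open $O\subset M^2$. Then the time-$t$ system has at most one stationary measure, which is ergodic and absolutely continuous. If such a measure exists and $0<h<\infty$, the system is Bernoulli over the noise.
\end{lemma}

\begin{proof}
The set $M^2\setminus\Delta$ is invariant, and on it $P_t$ has a continuous density. By Scheff\'e's lemma, $P_t$ is strong Feller there. Distinct ergodic stationary measures of a strong Feller kernel have disjoint supports, while here every stationary measure has full support. So there is at most one on $M^2\setminus\Delta$.

The one-point kernel is a marginal of $P_t$. It is therefore absolutely continuous, strong Feller and positive on nonempty open sets, which gives the first assertion. If $h>0$, Proposition~\ref{prop:K} gives the $K$-property and $\pi(\Delta)=0$. Then \eqref{eq:D} applies with $O=M^2\setminus\Delta$, and Theorem~\ref{thm:main} finishes the proof.
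\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sde}]
(a) A system that is Bernoulli over the noise is a $K$-system. Conversely, suppose that the time-$t$ system is a $K$-system. Let $z_0\in\operatorname{supp}\pi$ have a neighborhood $O$ on which H\"ormander's condition holds. For a large integer $j$ we have $P_{t/j}(z_0,O)>0$, and the measure $\pi$ does not depend on the time step. So the time-$t/j$ system satisfies (D). It is a $K$-system by (P2), and its entropy is finite by Ruelle's inequality \cite{LQ}. By Theorem~\ref{thm:main} it is Bernoulli over the noise, and then so is its $j$th power.

(b) As $d\ge2$, the manifold $M^2\setminus\Delta$ is connected. The Chow--Rashevskii theorem and the Stroock--Varadhan support theorem give the positivity required in Lemma~\ref{lem:global}. A stationary measure exists by compactness. It is absolutely continuous, so $h=t\sum_i\lambda_i^+$ by the entropy formula \cite{LY}, \cite[Chapter V]{LQ}. Now apply Lemma~\ref{lem:global}.
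\end{proof}

\subsection{The two-point motion of the fluid models}

Both models in Theorem~\ref{thm:fluid} have the form
\begin{equation}\label{eq:euler}
dx=V_0(x)\,dt+\sum_k\alpha_k\,dW^k,\qquad V_0(x)=B(x,x)-\epsilon Ax,\qquad x\in\R^d .
\end{equation}
Here the $\alpha_k$ are constant vectors, $A$ is symmetric and positive definite, and $B$ is a symmetric bilinear map with $x\cdot B(x,x)=0$. Each model has a basis $e_1,\dots,e_d$, with $B(e_i,e_i)=0$, that has the following two properties.

\begin{itemize}
\item[(E1)] Let $E\subset\R^d$ be a subspace that contains the $\alpha_k$, and contains $B(e_i,v)$ whenever $e_i,v\in E$. Then $E=\R^d$.
\item[(E2)] The linear maps $B(e_i,\cdot)$ generate the Lie algebra $\mathfrak{sl}_d(\R)$.
\end{itemize}

For Lorenz 96 take the standard basis. Then (E1) follows from $2B(e_i,e_{i+1})=-e_{i+2}$. For the Galerkin system take the sines and cosines. The complexified $B$ sends the pair $e^{ij\cdot x},e^{ik\cdot x}$ to a nonzero multiple of $e^{i(j+k)\cdot x}$ when $j+k$ is retained and $j,k$ are neither parallel nor of equal length. So (E1) follows from the hypoellipticity of $\mathcal K$.

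Property (E2) is proved in \cite{BBPS} for Lorenz 96 with $d\ge7$. It is proved in \cite{BPS}, in complex Fourier coordinates, for the Galerkin system with $N\ge392$. The same papers deduce that $\lambda_1>0$ for small $\epsilon$ \cite[Corollary D]{BBPS}, \cite[Theorem 1.1]{BPS}. Their normalizations of the noise are equivalent under rescaling.

The next proof uses the enlargement technique of Jurdjevic and Kupka \cite{JK}.

\begin{lemma}\label{lem:control}
Under \textup{(E1)} and \textup{(E2)}, equation \eqref{eq:euler} satisfies the hypotheses of Lemma~\ref{lem:global} on H\"ormander's condition and positivity, for every $t>0$.
\end{lemma}

\begin{proof}
If $B(e,e)=0$, then
\begin{equation}\label{eq:Y}
V_0(x+\ell e)=V_0(x)+\ell\,Y_e(x)\quad(\ell\in\R),\qquad Y_e(x)=2B(e,x)-\epsilon Ae .
\end{equation}
Call a Lie algebra of vector fields \emph{saturated} if it contains the $\alpha_k$, and contains $Y_e$ whenever it contains a constant field $e$ with $B(e,e)=0$. For constant $v$ we have $[v,Y_e]=2B(e,v)$. By (E1), a saturated algebra contains all constant fields. By (E2), it then contains the Lie algebra of the group $\mathrm{SL}_d(\R)\ltimes\R^d$. This group acts transitively on pairs of distinct points.

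Since $[e,V_0]=Y_e$, the ideal generated by the $\alpha_k$ is saturated. The map $V\mapsto V^{(2)}$ preserves brackets, so H\"ormander's condition holds off the diagonal.

For positivity, consider the control system $\dot x=V_0(x)+\sum_ku_k(t)\alpha_k$ with bounded controls. Let $\mathcal S$ be the set of locally uniform limits of its time-$T_j$ maps, where $T_j\to0$. This set is closed under composition and under locally uniform limits. So the invertible affine maps $g$ with $g,g^{-1}\in\mathcal S$ form a closed subgroup of the affine group.

The Lie algebra of this subgroup is saturated. It contains the $\alpha_k$, by using large controls for short times. Suppose that it contains a constant field $e$ with $B(e,e)=0$, and let $u\ne0$ be real. Translate by $\ell e$, follow $V_0$ for the time $u/\ell>0$, and translate back. By \eqref{eq:Y}, the result is the time-one map of $(u/\ell)V_0+uY_e$. It tends to $\exp(uY_e)$ as $|\ell|\to\infty$. So $\exp(uY_e)\in\mathcal S$ for all real $u$, as required. Hence $\mathcal S\supset\mathrm{SL}_d(\R)\ltimes\R^d$.

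Let $z,z'\notin\Delta$. Choose $g\in\mathcal S$ that sends the time-$t$ image of $z$ under the flow of $V_0$ to $z'$. Follow $V_0$ for the time $t-T_j$, and then use a control of duration $T_j$ that approximates $g$. At time $t$ the pair is arbitrarily close to $z'$. The noise is additive, so the solution depends continuously on the Wiener path in the uniform norm. Therefore $P_t(z,\cdot)$ charges every neighborhood of $z'$.
\end{proof}

\subsection{Integrability and the entropy formula}

Let $\phi_t$ be the flow of \eqref{eq:euler}. We use Biskamp's entropy formula on $\R^d$ \cite[Theorem 3.8]{Bis}, in the form recorded in \cite[Section 3]{HZ1}. It states that $h=t\sum_i\lambda_i^+$ if $\rho$ is ergodic and absolutely continuous and the following condition holds. For every integer $j\ge1$, the function
\begin{equation}\label{eq:int}
\log^+\sup_{|y-x|<1}\Big(|D\phi_{jt}(y)|+|D^2\phi_t(y)|+|D\phi_t^{-1}(\phi_ty)|+|D^2\phi_t^{-1}(\phi_ty)|\Big)
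\end{equation}
is integrable with respect to $\rho(dx)$ and the noise.

\begin{proof}[Proof of Theorem~\ref{thm:fluid}]
Fix $T>0$. Put $\widetilde W=\sum_k\alpha_kW^k$ and $W_*=\sup_{[0,T]}|\widetilde W|$. For a solution $x$ of \eqref{eq:euler}, let $u=x-\widetilde W$. Since $u\cdot B(u,u)=0$,
\[
\Big|\frac{d}{dt}|u|^2\Big|\le C(1+W_*)|u|^2+C(1+W_*)^4\qquad\text{on }[0,T].
\]
So solutions exist globally in both time directions, $\phi_t$ is a diffeomorphism of $\R^d$, and
\[
R:=\sup_{|y-x|<1}\ \sup_{0\le t'\le T}|\phi_{t'}y|\le(2+|x|)\,e^{C_T(1+W_*)} .
\]
It\^o's formula for $|x|^2$ and the Krylov--Bogolyubov argument give a stationary measure $\rho$ with finite second moment. By Lemmas~\ref{lem:control} and~\ref{lem:global}, it is unique, absolutely continuous, and ergodic for every time step.

The variable $W_*$ has Gaussian tails, so $R$ is integrable. The derivative $DV_0$ is affine and $D^2V_0$ is constant. Applying Gronwall's inequality to the first and second variational equations, forward and backward in time, bounds \eqref{eq:int} by $C_T(1+R)$ with $T=jt$. Hence $h=t\sum_i\lambda_i^+$. If $\lambda_1>0$, then $0<h<\infty$, and Lemma~\ref{lem:global} shows that the time-$t$ system is Bernoulli over the noise.
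\end{proof}

\end{document}
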